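\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\title{Arithmetic Weil--Petersson volumes\\ and a cut-and-join recursion in all genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\ocM{{\overline{\mathcal M}}}
\def\cT{{\mathcal T}}
\def\sH{{\sf H}}
\def\sV{{\sf V}}
\def\sS{{\sf S}}
\def\sa{{\sf a}}
\def\Aut{{\rm Aut\,}}
\def\hdeg{\widehat{\deg}\,}
\def\hL{\widehat\Lambda}
\def\p{\partial}
\def\la{\langle}
\def\ra{\rangle}
\def\QED{\hfill$\square$\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\maketitle

\begin{abstract}
On the moduli stack of stable curves over $\Z$, we study the arithmetic volume, that is, the top arithmetic self-intersection number of the Weil--Petersson line bundle. We prove a cut-and-join recursion that determines it for every genus, every number of marked points, and all boundary lengths.
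\end{abstract}

\tableofcontents

\section{Introduction}

The {\em Weil--Petersson volume} of $\ocM_{g,n}$ is, up to a constant, the degree of the top power of the line bundle $\kappa_1$. The moduli space and this bundle are defined over the integers, and the hyperbolic metrics of the curves make the bundle Hermitian. Therefore the next power of $\kappa_1$ also has a degree, in the sense of Arakelov. This real number is the {\em arithmetic volume}, or the height, of the moduli space.

The ordinary volumes are computed by Mirzakhani's recursion~\cite{Mi}. Arithmetic volumes are known for modular curves~\cite{Ku} and for several other Shimura varieties, see for example~\cite{BBK,JP}. The Arakelov geometry of $\ocM_{g,n}$ was developed in~\cite{Fr}, but we know of no published computation of its arithmetic Weil--Petersson volume in positive dimension. In this paper we compute it for all $g$ and $n$.

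The usual way to find a degree or a height is to take a section of the bundle and pass to its divisor. This is how Kazarian, Lando and Zvonkine~\cite{KLZ} obtain a recursion for the degrees of strata in genus~0 Hurwitz spaces, that is, for double Hurwitz numbers. They ask for versions of the method that work in higher genus. For heights there is a specific difficulty. When $g\ge3$, no multiple of $\kappa_1$ is a boundary class, so every section has a divisor of unknown height.

We overcome it by making the moduli space look like a Hurwitz space. The level curves of $|f|$ slice the source of a meromorphic function $f$ into cylinders and pairs of pants. We slice hyperbolic surfaces in a similar way along geodesics. Up to boundary terms, the moduli space can then be replaced by a cycle of sliced surfaces on which the $(g+1)$st power of the Weil--Petersson form vanishes identically. On this cycle heights depend only on Chow classes, and the double ramification relations move these classes to the boundary.

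The slicing is modelled on light-cone diagrams~\cite{GW} and on the leaky tropical covers of~\cite{CMR}. The shape of the recursion recalls the splitting formulas of~\cite{BSSZ}. A cut-and-join operator for the ordinary volumes was found in~\cite{Al}.

\subsection{Arithmetic volumes}

Put $m=2g-2+n>0$ and $N=3g-3+n$. To a length $\ell$ we always associate the number $x=\ell^2/4\pi^2$. Fix $b\in\R^n$ and set
$$
x_i=b_i^2/4\pi^2,\qquad \Lambda=\kappa_1+\sum x_i\psi_i,\qquad V_{g,n}(b)=\frac1{N!}\int_{\ocM_{g,n}}\Lambda^N .
$$
All integrals are taken in the sense of stacks.

Take a hyperbolic surface with geodesic boundaries of lengths $|b_i|$, length zero meaning a cusp, and glue a half-infinite flat cylinder to each boundary. Every smooth pointed curve arises in this way exactly once~\cite{Mo}. The resulting metric $\rho\,|dz|$ gives the norm $\|dz\|=1/\rho$ on $\omega_{\log}$, and hence a norm on the Deligne pairing $\kappa_1=\la\omega_{\log},\omega_{\log}\ra$. On $\psi_i$ we put $\|dw\|=1$, where $w$ identifies the $i$th cylinder with the punctured unit disk. We obtain a Hermitian bundle $\hL$. Its metric is continuous on $\ocM_{g,n}$, and its curvature $\Omega$ is the Weil--Petersson form divided by $2\pi^2$; see~\cite{Wo,Fr} for $b=0$ and Section~\ref{Ssec:poly} in general.

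We use arithmetic Chow groups~\cite{GS,Gi} with real coefficients. Our degree $\hdeg$ is {\em twice} the usual one, so that the class $\sa(\eta)=(0,\eta)$ has degree $\int\eta$. Let $\hL_0$ be the bundle $\Lambda$ with a smooth metric of curvature $\omega_0$, and write $\|\cdot\|^2=e^{-v}\|\cdot\|_0^2$. The arithmetic volume is
$$
h_{g,n}(b)=\frac{\hdeg\hL^{N+1}}{(N+1)!}
=\frac1{(N+1)!}\Bigl(\hdeg\hL_0^{N+1}+\int v\sum_{j=0}^N\Omega^j\omega_0^{N-j}\Bigr).
$$
For a stable graph $\Gamma$ with lengths $\ell_e$ on the edges, put $h_\Gamma=\sum_v h_v\prod_{v'\ne v}V_{v'}$, the sum and the product being taken over the vertices. We write $\theta=h_{0,3}$, and $\theta_\Pi=h_\Pi$ when $\Pi$ is trivalent. Finally, let
$$
M(b,\ell)=2\log\frac{1+e^{(b-\ell)/2}}{1+e^{(-b-\ell)/2}} .
$$

\begin{proposition}\label{Prop:Init}
Let $\zeta'(s,a)$ be the $s$-derivative of the Hurwitz zeta function. Then
\begin{multline*}
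\theta(\ell_1,\ell_2,\ell_3)=8\zeta'(-1)+4\log2-2+\sum_{j=1}^3\Bigl(\ell_j+8\,{\rm Re}\,\zeta'\bigl(-1,1+\tfrac{i\ell_j}{2\pi}\bigr)\Bigr)\\
-8\sum_{\pm,\pm}{\rm Re}\,\zeta'\bigl(-1,\tfrac12+\tfrac{i(\ell_1\pm\ell_2\pm\ell_3)}{4\pi}\bigr).
\end{multline*}
For $(g,n)=(1,1)$ and $(2,0)$ we have
$$
(N+1)h_{g,n}=\sum_\Delta\frac{\nu_\Delta h_\Delta}{|\Aut\Delta|}
+\frac1{|\Aut\Pi|}\int_{\R_+^N}\chi\Bigl(\theta_\Pi+\sum_e(\nu_e-x_e)\frac{\p\theta_\Pi}{\p x_e}\Bigr)dx,
$$
where $\Delta$ runs over the graphs with one edge, of length zero. For $(1,1)$, the graph $\Pi$ is a loop, $\nu=(1+b^2/4\pi^2)/12$ and $\chi=M(b,2\ell)/b$. For $(2,0)$, it consists of two loops of lengths $\ell_1,\ell_2$ and a bridge of length $\ell_0$; we have $\nu=1/5$ for a loop, $\nu=7/5$ for a bridge, and
$$
\chi=\frac2{3\pi\ell_0}\arctan\bigl(e^{-\ell_0/4-\ell_1/2}\bigr)M(\ell_0,2\ell_2)+(\ell_1\leftrightarrow\ell_2).
$$
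\end{proposition}

These are the initial conditions of the recursion.

\subsection{Level graphs and leaks}

A {\em level graph} is a stable graph $\Gamma$ of type $(g,n)$ whose vertices are distributed among nonempty levels $0,\dots,r$ so that no edge has both ends on one level. We denote its number of edges by $E$. The graph without edges is allowed. For $1\le j\le r$, the $j$th {\em cut} $c_j$ is the set of edges joining the levels $<j$ to the levels $\ge j$.

The {\em leaks} are random numbers $k_1,\dots,k_m$ with $\sum k_i=-\sum b_i$, whose joint density is proportional to $\prod 1/\cosh(k_i/4)$. The {\em defect} of the $j$th cut is
$$
y_j=\sum_{e\in c_j}\ell_e-\sum_{i\ {\rm below}}b_i-(k_1+\dots+k_{m_j}),\qquad
m_j=\sum_{v\ {\rm below}}(2g_v-2+n_v),
$$
where ``below'' refers to the legs and vertices on the levels $<j$. Let $W_\Gamma(\ell)$ be the probability that all $y_j$ are negative. For $r=1$, let $w_\Gamma(\ell)$ be the density of $y_1$ at zero.

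\subsection{Strata and their degrees}

Let $\psi_e$ be the sum of the two $\psi$-classes at a node $e$. Denote by $\cT$ the subring of the Chow ring of $\ocM_{g,n}$ generated by $\kappa_1$, the $\psi_i$, and the push-forwards from the strata $\ocM_\Gamma$ of monomials in the $\psi_e$. Its restriction to a stratum lies in the tensor product of the rings $\cT$ of the vertices.

By singling out an edge we write such a push-forward as $i_*\beta$, where $i:\ocM_\Delta\to\ocM_{g,n}$ is the gluing map of a graph with one edge. The letter $\beta$ will always denote a class of this kind. For an edge $e$ of any graph $\Gamma$, contract all the other edges. We denote by $\beta_e$ the sum of the pull-backs of $\beta$ to $\ocM_\Gamma$ over all identifications of the contracted graph with $\Delta$.

Let $u$ be a variable of degree~1. For $P\in\cT[u]$, define
$$
\sV(P)=\sum_\Gamma\frac{(-1)^r}{|\Aut\Gamma|}\int_{\R_+^E}W_\Gamma\Bigl(\int_{\ocM_\Gamma}P^{(E)}\bigl(\Lambda+\sum x_e\psi_e\bigr)\Bigr)dx .
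$$
Here $\Gamma$ runs over the level graphs and $P^{(E)}$ is the $E$th derivative in $u$. This function involves only ordinary intersection numbers. The unknown of the recursion is its arithmetic counterpart $\sH$.

Let $C$ be a level graph with two vertices. Give the edge $e$ the signed length $b=-\ell_e$ at the lower vertex and $b=\ell_e$ at the upper one. We define $\sH_C$ by substituting $u=u_-+u_+$ and applying the Leibniz rule
\begin{equation}\label{Leib}
\sH_C(P_-P_+)=\sH(P_-)\sV(P_+)+\sV(P_-)\sH(P_+).
\end{equation}
The {\em cut-and-join sum} of polynomials $P_e$ attached to the edges of these graphs is
$$
\sS(P_e)=\sum_C\frac1{E!}\sum_{e}\int_{\R_+^E}w_C\,\sH_C\bigl(P_e^{(E-1)}\bigr)\,d\ell_e\prod_{e'\ne e}dx_{e'} .
$$

\subsection{The recursion}

\begin{theorem}\label{Thm:Rec}
Let $(g,n)\ne(2,0)$ and $b\in\R^n$. The function $\sV$ vanishes on the ideal $u^{g+1}\cT[u]$. On this ideal there is a linear function $\sH$, concentrated in degree $N+1$, such that for all $P$ in the ideal
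\begin{align}
\frac{\sH(u^{N+1})}{(N+1)!}&=\sum_\Gamma\frac{(-1)^r}{|\Aut\Gamma|}\int_{\R_+^E}W_\Gamma\,h_\Gamma\,dx,\label{R1}\\
\sH(uP)&=\sH(\Lambda P)-\sS(x_eP),\label{R2}\\
\sH(P\,i_*\beta)&=\sH_\Delta(P\beta)+\sS(P\beta_e).\label{R3}
\end{align}
If $\Delta$ is a loop, then $\sH_\Delta$ is the function $\sH$ of type $(g-1,n+2)$ with lengths $(b,0,0)$. Otherwise $\sH_\Delta=0$. All the integrals converge absolutely.
\end{theorem}

The genera of the vertices of $C$ satisfy $g_-+g_+=g-E+1$. Thus in each monomial to which~\eqref{Leib} is applied, at least one factor lies in its ideal. If a value of $\sH$ in~\eqref{Leib} is undefined, it is multiplied by zero and is to be omitted.

\begin{theorem}\label{Thm:Det}
Proposition~\ref{Prop:Init} and Theorem~\ref{Thm:Rec} determine $h_{g,n}(b)$ for all $g$, $n$ and $b$. They express it, by a finite algorithm, as a finite sum of integrals of $\theta$ and its first derivatives against explicit kernels.
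\end{theorem}

Indeed, the graph without edges contributes $h_{g,n}$ to~\eqref{R1}. Equation~\eqref{R2} lowers the power of $u$ to $g+1$. The remaining class turns out to be a boundary class, so that~\eqref{R3} applies. The details are in Section~\ref{Sec:End}.

\subsection{Examples}

Take $(g,n)=(0,4)$ and $b=0$. Put $\theta(x)=\theta(0,0,\ell)$, and let ${\bf E}$ be the mean over $\ell=|k_1|$. Then~\eqref{R3} gives $\sH(u\kappa_1)=2{\bf E}\theta$, and~\eqref{R2} gives $\sH(u^2)=2{\bf E}[(1-3x)\theta]$. By~\eqref{R1},
$$
h_{0,4}(0)={\bf E}\Bigl[(1-3x)\theta+6\int_0^x\theta\,dx\Bigr]
=48\zeta'(-1)-480\zeta'(-3)+\frac{124}{15}\log2-\frac{14}3 .
$$
The last equality is obtained by inserting the Mellin integral for $\zeta(s,a)$. We expect $h_{g,n}(0)$ to have a closed form of this kind for all $g$ and $n$, but we do not prove this.

For $(g,n)=(1,2)$ and $b=0$, the vanishing of $\sV(u^2/2)$ is the equality $\frac1{16}-\frac{17}{720}-\frac7{180}=0$.

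\section{An identity for the lengths of cuts}

Let $X$ be a hyperbolic surface, possibly disconnected, with signed boundary lengths $b_i$ and Euler characteristic $-m$. A {\em cut} of $X$ is a decomposition into nonempty subsurfaces $X_-$ and $X_+$ along a geodesic multicurve $c$, each curve of which has $X_-$ on one side and $X_+$ on the other. If $X$ is disconnected, $c$ may be empty. A {\em chain} is a sequence of $r\ge0$ cuts with strictly increasing $X_-$. The topological types of chains are the level graphs. Put
$$
A(X)=\sum_{\rm chains}(-1)^r\,{\rm Prob}(y_1<0,\dots,y_r<0).
$$
The number of chains whose cuts have length at most $R$ grows polynomially in $R$. A chain containing a cut of length $R$ has probability $O(R^me^{-R/2})$, and the same holds for the derivatives of this probability. Hence the series converges and can be differentiated termwise.

\begin{theorem}\label{Thm:Id}
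If $m\ge2$ and $X$ is not a closed surface of genus~$2$, then $A(X)=0$.
\end{theorem}

\begin{lemma}\label{Lem:empty}
If $X$ is disconnected, then the chains all of whose cuts have $c=\emptyset$ contribute zero to $A(X)$.
\end{lemma}

\paragraph{Proof.} Distribute the leaks among the components according to their Euler characteristics. Let $d_v$ be the sum of the leaks and of the $b_i$ of the component $v$. The law of the leaks is symmetric. So the contribution is the mean of $\sum(-1)^r$ over the chains of sets $S$ of components with $\sum_S d_v>0$. We have $\sum d_v=0$, and almost surely some $d_v$ is positive. The inclusions $S\subset S\cup\{v\}\supset\{v\}$ contract the poset of these sets, so its reduced Euler characteristic is zero. \QED

\paragraph{Proof of Theorem~\ref{Thm:Id}.} Let $m=2$. By the lemma we may assume that $X$ is connected, and by continuity that $\sum b_i\neq0$. Consider a cut of length $\ell$, and let $b_\pm$ be the sum of the $b_i$ on $X_\pm$. An integration by partial fractions shows that this cut and its reverse have total probability
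$$
\bigl(M(b_-,\ell)+M(b_+,\ell)\bigr)\big/(b_-+b_+).
$$
Mirzakhani's identity~\cite{Mi} states that
$$
b_i=\sum M(b_i,\ell'+\ell'')+\frac12\sum_{j\ne i}\sum\bigl(M(b_i+b_j,\ell)+M(b_i-b_j,\ell)\bigr).
$$
The first sum is over pairs of geodesics bounding a pair of pants with the $i$th boundary. The second is over geodesics bounding one with the $i$th and $j$th boundaries. Add these identities over $i$. As $M$ is odd in $b$, the terms with $b_i-b_j$ cancel. We find that the probabilities of all cuts add up to~1, that is, $A=0$.

Let $m\ge3$. Given that the defect of a cut is zero, the leaks on its two sides are independent and are distributed as the leaks of $X_-$ and $X_+$. Therefore
$$
dA(X)=\sum_{\rm cuts}w\,A(X_-)A(X_+)\,d\ell(c).
$$
This vanishes by induction, so $A$ is constant on the Teichm\"uller space.

Let the length $\varepsilon$ of a simple geodesic $\delta$ tend to zero, keeping the other Fenchel--Nielsen coordinates bounded. A cut that crosses $\delta$ does so at least twice, and has length at least $4\log(1/\varepsilon)$ by the collar lemma. A multicurve of length at most $R$ has Dehn--Thurston coordinates $O(R)$, except for its twist about $\delta$, which is $O(R/\varepsilon)$. So the chains crossing $\delta$ contribute at most a constant times
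$$
\varepsilon^{-1}\sum_{R\ge4\log(1/\varepsilon)}R^{2N+m}e^{-R/2},
$$
which tends to zero. The other chains are the chains of $X\setminus\delta$. Thus $A$ does not change when $\delta$ is replaced by two cusps. Repeating this we reach a disjoint union of pairs of pants, to which Lemma~\ref{Lem:empty} applies. \QED

\section{Grafted surfaces}

To {\em graft} a geodesic $e$ is to insert along it a flat cylinder, whose height we write as $\ell_et_e/4\pi$. The grafted metric is of class $C^{1,1}$ and defines norms on $\kappa_1$ and $\psi_i$ as before. We denote by $\varphi_\kappa$ and $\varphi_i$ their {\em potentials}, that is, $-\log\|\cdot\|^2$ of a given vector. For two metrics on the same curve, the definition of the Deligne norm gives
\begin{equation}\label{Del}
\varphi_\kappa(\rho')-\varphi_\kappa(\rho)=\int\log(\rho'/\rho)^2\,\bigl(c_1(\rho)+c_1(\rho')\bigr).
\end{equation}
Here $2\pi c_1$ is the area form on the hyperbolic part, and is zero on the cylinders.

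\begin{lemma}\label{Lem:var}
In a family of grafted metrics on a fixed pointed curve we have
$d\varphi_\kappa=\sum x_e\,dt_e-\sum x_i\,d\varphi_i$.
\end{lemma}

\paragraph{Proof.} Let $f$ be the variation of $\log\rho^2$. By~\eqref{Del}, $\pi\,d\varphi_\kappa$ is the integral of $f$ over the hyperbolic part. The integral over the whole surface is the variation of the total area. The hyperbolic area is constant, so each cylinder, of height $a$, contributes $d(\ell a)$ to it. On this cylinder $f$ has mean $2\,d\ell/\ell$ on every circle. Its net contribution is thus $d(\ell a)-2a\,d\ell=\pi x\,dt$. For an infinite cylinder, remove a small fixed disk around the marked point; then $dt$ tends to $-d\varphi_i$. \QED

\subsection{The three-holed sphere}\label{Ssec:pants}

Put $\lambda_j=\ell_j/2\pi$. The projective structure of a pair of pants with its three infinite cylinders is given by the hypergeometric equation with exponent differences $i\lambda_j$. Its Schwarzian $S$ is affine in $x$. Let $z$ be a standard coordinate at the $j$th point, and write the ratio of the Frobenius solutions there as $\zeta_j^{i\lambda_j}$, with $\zeta_j=z+O(z^2)$. The function $\zeta_j$ is even in $\lambda_j$, hence analytic in $x$, including at $x_j=0$. The $j$th cylinder is the disk $|\zeta_j|\le r_j$, where~\cite{HJ,Fi}
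\begin{equation}\label{radius}
\lambda_1\log r_1=-\frac\pi2+{\rm Im}\Bigl(2\log\Gamma(1+i\lambda_1)-\sum_{\pm,\pm}\log\Gamma\bigl(\tfrac12+\tfrac i2(\lambda_1\pm\lambda_2\pm\lambda_3)\bigr)\Bigr).
\end{equation}
The connection formulas give this modulo $\pi$. The branch is fixed by the fact that $r_1e^{\pi/2\lambda_1}$, the radius of the end of the funnel, has a finite nonzero limit at a cusp.

By definition, $\theta$ is the potential of an integral generator of $\Lambda$. Lemma~\ref{Lem:var} gives $\p\theta/\p x_j=-\log r_j^2$. Since $\p_a\zeta'(-1,a)=\log\Gamma(a)+a-\frac12-\frac12\log2\pi$, this proves the first formula of Proposition~\ref{Prop:Init} up to a constant.

To find the constant, uniformize the sphere with three cusps by the modular function $z(\tau)$, and make the cusps flat above ${\rm Im}\,\tau=Y$. The sections $dz/z(1-z)$ and $dz/(1-z)$ of $\omega_{\log}$ have disjoint divisors over $\Z$. Their norms are $\pi\,{\rm Im}\,\tau\,|\vartheta_3|^4$ and $\pi\,{\rm Im}\,\tau\,|\vartheta_2|^4$. Using $\vartheta_2\vartheta_3\vartheta_4=2\eta^3$ and Kronecker's limit formula, as in~\cite{Ku}, we get
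\begin{align*}
\frac{\theta(0)}2&=\lim_{Y\to\infty}\Bigl(1-\log\pi Y-\frac3\pi\int_{F_Y}\log\bigl(2^{4/3}\pi\,{\rm Im}\,\tau\,|\eta|^4\bigr)\,d{\rm Area}\Bigr)\\
&=24\zeta'(-1)-1+\frac83\log2,
\end{align*}
where $F_Y$ is the truncated modular domain. This agrees with Proposition~\ref{Prop:Init}.

\subsection{Polydisks of grafted surfaces}\label{Ssec:poly}

Fix a pants decomposition $\Pi$. Glue its spheres by the equations $\zeta\zeta'=q_e$. If
$$
\log|q_e|^2=-\p\theta_\Pi/\p x_e-t_e,\qquad t_e\ge0,
$$
we obtain the surface with lengths $\ell_e$, grafting parameters $t_e$, and twist angles $2\pi\tau_e=\arg q_e$. For fixed $x$, the values of $q$ fill a polydisk; these are the complex earthquakes of~\cite{Mc}. The resulting map $p(x,q)$ to $\ocM_{g,n}$ is smooth, including at $x_e=0$, and holomorphic in $q$. It pulls the equations of the boundary back to $q_e$ times a unit, and this unit does not depend on $x$ at $q=0$.

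The frame $\sigma_i=d\zeta_i$ of $p^*\psi_i$ is smooth, holomorphic in $q$, integral at $q=0$, and has norm independent of $q$. The bundle $p^*\kappa_1$ has a frame $\sigma_0$ with the same properties. To see this, equip each sphere with an auxiliary metric, smooth in $x$ and equal to $|d\zeta/\zeta|$ near the three disks. These metrics glue. The glued metric is locally independent of $q$, so the square of its curvature vanishes on the family over the polydisk. Hence the norm it induces on $\kappa_1$, which is continuous at the nodal curves, is flat. By~\eqref{Del} it differs from the grafted norm by a factor independent of $q$. We take for $\sigma_0$ a flat section; it is smooth in $x$ by the Poisson formula.

Put $\sigma=\sigma_0\prod\sigma_i^{x_i}$. Let $\varpi_0,\varpi_i$ be the connection forms of the smooth reference metrics in the frames $\sigma_0,\sigma_i$. We extend $v$ to grafted surfaces as the difference between the grafted and the reference potentials of $\Lambda$, minus $\sum x_et_e$. Then
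\begin{equation}\label{v}
v=\theta_\Pi+\sum x_e\log|q_e|^2+\log\|\sigma\|_0^2 .
\end{equation}
Denote by $v_i$ the difference of the two potentials of $\psi_i$. Differentiating~\eqref{v} we get
\begin{equation}\label{dv}
dv=\alpha+\bar\alpha-\sum t_e\,dx_e+\sum v_i\,dx_i,\qquad
\alpha=\sum x_e\frac{dq_e}{q_e}+\varpi_0+\sum x_i\varpi_i .
\end{equation}
Put $v^c=(\alpha-\bar\alpha)/4\pi i$ and $\Omega=\omega_0+dv^c$. For fixed $b$ we have
\begin{equation}\label{Omega}
\Omega=\sum dx_e\wedge d\tau_e .
\end{equation}
The next lemma is a version for grafted surfaces of the theorem of Zograf and Takhtajan~\cite{ZT} on the differential of the Liouville action.

\begin{lemma}\label{Lem:type}
A product of $N+1$ forms, each of which is $\alpha$, $d\alpha$, or the pull-back of a $(1,0)$-form on $\ocM_{g,n}$, is zero. On the surfaces grafted along a given multicurve, $\alpha$ does not depend on the choice of $\Pi$ containing this multicurve.
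\end{lemma}

\paragraph{Proof.} By continuity, it suffices to show that $\alpha$ is a combination of pull-backs of $(1,0)$-forms where $\p p/\p q$ is invertible. There, complete a coordinate field $\p/\p x$ to a real field $Y$ tangent to the fibers of $p$, by adding a field in the $q$-directions. Comparing Lemma~\ref{Lem:var} with~\eqref{dv} gives ${\rm Re}\,\alpha(Y)=0$. But $\alpha(Y)$ is holomorphic in $q$. It vanishes at $q=0$, because the frames and the units above do not depend on $x$ there. So $\alpha(Y)=0$. Since $\alpha$ also kills $\p/\p\bar q_e$, the first claim follows.

On the space of surfaces grafted along a given multicurve, $p$ is analytic and has an open set in its image, so it is a submersion on a dense set. On this set the first claim and~\eqref{dv} determine $\alpha$. \QED

\subsection{Estimates}

Let $\gamma\ge0$ be the potential of the equation of the boundary divisor for a smooth metric. In estimates, $C$ denotes constants depending only on the topological type and on the smooth data.

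\begin{lemma}\label{Lem:est}
Suppose that $b$ is fixed and that all lengths are at most $R$, where $R\ge2$. Put $\mu_e=t_e+1/\ell_e$.\\
{\bf a)} The pull-back of a unit $(1,0)$-covector on $\ocM_{g,n}$ is $\sum(A_e\,dq_e/q_e+B_e\,d\ell_e)$, where $|A_e|\le R^Ce^{-\mu_e/C}$ and $|B_e|\le R^C$.\\
{\bf b)} The mean of $|v|+\gamma$ over the twists is at most $R^C(1+\sum\mu_e)$.
\end{lemma}

\paragraph{Proof.} {\bf a)} The covector is a section $\phi$ of $\omega_{\log}^2$ that vanishes at the marked points and is $O(|z|+|z'|)$ in a neck $zz'={\rm const}$. Let $\rho_0$ be the complete hyperbolic metric of the punctured curve and $\iota$ its injectivity radius. Then $|\phi|\le C\rho_0^2e^{-1/C\iota}$. Moreover $\rho_0\le\rho$ by the Schwarz lemma.

Up to a constant, $A_e$ is the constant Laurent coefficient of $\phi/(d\zeta/\zeta)^2$. Computing it on the geodesic gives $|A_e|\le C\ell_e^2$. If $\mu_e$ is large, the cylinder and its collar form an annulus of modulus at least $\mu_e/C$. Computing $A_e$ on the middle circle of this annulus gives the exponential bound.

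Put $w=\log\zeta$ and $U=\p w/\p x_e=\sum_{j\ge1}U_j\zeta^j$. Up to a constant, the coefficient of $dx_e$ is the sum of the integrals of $\phi\cdot U\p_w$ over the circles $|\zeta|=r$. So it is at most $CR^2\max|U|$. Differentiating the equality $S=\{e^{i\lambda w},z\}dz^2$ gives
$$
U'''+\lambda^2U'+{\rm const}=\dot S/dw^2,
$$
where $\dot S=\p S/\p x_e$ is a fixed rational differential and the primes denote $\p_w$. By Cauchy's inequalities, $j^2|U_j|r^j$ is at most $C$ times the integral of $|\dot S|$ over $r/2<|\zeta|<r$. The double poles of $\dot S$ are at the points belonging to $e$. By Koebe's theorem the annulus stays at distance at least $r'/8$ from such a point, where $r'$ is the radius of the cylinder at this point. Hence $\max|U|\le C(1+|\log r'|)\le R^C/\ell_e$ by~\eqref{radius} and Stirling's formula. As $dx_e=\ell_e\,d\ell_e/2\pi^2$, this bounds $B_e$.

{\bf b)} By~\eqref{Del} and the Schwarz lemma, $\varphi_\kappa$ and $\varphi_i$ are at least the potentials defined by $\rho_0$ and its cusp coordinates. The latter are continuous on $\ocM_{g,n}$, as the polydisks with $b=0$ show. Thus the differences between $\varphi_\kappa,\varphi_i$ and the reference potentials are bounded below by $-C$. Also $\gamma\ge0$. So it suffices to bound the means of these functions from above.

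Each difference, as well as $\gamma+\sum\log|q_e|^2$, is smooth on the polydisk, and its $dd^c$ is the pull-back of a smooth form. By Jensen's formula and~(a), its mean is within $R^C$ of its value at $q=0$. This value is bounded by means of~\eqref{radius}. \QED

\section{From the identity to the recursion}

In this section the surface may be disconnected. We also allow finite sequences of surfaces, each with its own leaks and its own chain, such as the pair $(X_-,X_+)$ defined by a cut. Then $g$ is the sum of the genera. All the arguments apply to sequences word for word. Until Section~\ref{Ssec:Proof} the leaks are fixed and generic, unless we say that we average them.

\subsection{Cycles of grafted surfaces}

Consider hyperbolic surfaces with a chain of type $\Gamma$ and with numbers $s_1,\dots,s_r\ge0$. Graft each curve $e$ of the chain with
$$
t_e=\frac{2\pi^2}{\ell_e}\sum_{j:\,e\in c_j}s_j,\qquad\mbox{so that}\qquad \sum t_e\,dx_e=\sum s_j\,dy_j .
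$$
Fix $T\ge0$ and require each point $(y_j,s_j)$ to lie on the boundary of the half-strip $\{y\le0,\ 0\le s\le T\}$. We call a cut {\em idle} if $s_j=0$, {\em active} if $y_j=0$, and {\em saturated} if $s_j=T$. A choice of one state for every cut defines a {\em cell}. We orient the union of the cells as the preimage of the product of the boundaries of the half-strips, in such a way that the cell with all cuts idle has the complex orientation. Denote by $Z^T$ the sum of these unions over all $\Gamma$, with signs $(-1)^r$.

By Bers' theorem~\cite[Chapter~5]{Bu}, each cell is covered by a bounded number of the charts of Section~\ref{Ssec:poly}, with lengths at most $R=C(1+|k|+|b|)$. In a chart it is the product of a polytope in $\ell$, a torus in $\tau$, and a cube in $s$. If we allow zero lengths, $Z^T$ becomes compact, and $v$, $v^c$, $\Omega$ are smooth on its cells.

The boundary of $Z^T$ consists of the faces $\ell_\delta=0$. Such a face is a circle bundle over the cycle $Z^T_\Delta$ of the surface with $\delta$ replaced by two cusps. On this face $v^c$, $\Omega$, and the pull-backs of smooth forms do not contain $d\tau_\delta$. The cycle $Z^0$ is the moduli space, so $Z^T$ has degree~1 over $\ocM_{g,n}$.

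From now on we add $\sum s_jy_j$ to $v$. Since $y_j\,ds_j=0$ on every cell, \eqref{dv} becomes $dv=\alpha+\bar\alpha$. Let $P(u)$ be a polynomial whose coefficients are smooth arithmetic classes. Under an integral sign we replace these classes by their curvature forms. Define
$$
\la P\ra=\hdeg P(\hL_0)+\int_{Z^T}v\,Q(\Omega,\omega_0),\qquad Q(u,u_0)=\frac{P(u)-P(u_0)}{u-u_0}.
$$

We also need a version of this on the strata. Let $\Gamma$ be a level graph with given $x_e$. Perform the same construction on the surface cut along the edges of $\Gamma$, using the chains that refine $\Gamma$. We put $s_j=T$ for the cuts of $\Gamma$, and we compute all the defects on the uncut surface. We obtain a cycle $Z^T_{\Gamma,x}$ over $\ocM_\Gamma$ and a bracket $\la\ \ra_{\Gamma,x}$, for the reference bundle $\hL_0+\sum x_e\widehat\psi_e$. The cuts of $\Gamma$ are called {\em pinched}.

To fix the metrics on the $\psi_e$, choose a Green function supported in a tubular neighborhood of the normalized boundary. It gives each local branch $D_e$ of the boundary a Green function $\gamma_e$, and thus a metric on its conormal bundle $\psi_e$. On $Z^T_{\Gamma,x}$, for an edge $e$ of $\Gamma$, we denote by $\gamma_e$ the leading part of this function,
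$$
\gamma_e=-\log|q_e|^2+\log\|d\zeta\otimes d\zeta'\|_0^2=t_e+\p\theta_\Pi/\p x_e+\log\|d\zeta\otimes d\zeta'\|_0^2 .
$$
By~\eqref{dv}, when these $x_e$ vary we have $dv=\alpha+\bar\alpha+\sum\gamma_e\,dx_e$.

\'Etale locally, a class $i_*\beta$ is a polynomial in the branches $D_e$. The same polynomial in the arithmetic divisors $(D_e,\gamma_e)$, expanded by the star product, gives a smooth arithmetic class
$$
\widehat\xi=i_*\widehat\beta+\sa(G),\qquad G=\sum_e\gamma_e\tilde\beta_e .
$$
Here $\tilde\beta_e$ is a closed form near $D_e$, a polynomial in the curvatures of the branches, that extends the curvature of $\widehat\beta_e$. We restrict $\widehat\xi$ to a stratum factor by factor. The result is $-\sum_{e\in\Gamma}\widehat\psi_e\widehat\beta_e$ plus a class of the same kind as $\widehat\xi$, whose Green form $G_\Gamma$ comes from the branches transversal to the stratum.

\begin{lemma}\label{Lem:Stokes}
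The following formulas hold on $Z^T$, and likewise on $Z^T_{\Gamma,x}$.\\
{\bf a)} $\la(u-\hL_0)P\ra=\int vP(\Omega)$ and $\la\sa(\eta)P\ra=\int\eta P(\Omega)$.\\
{\bf b)} $\la\widehat\xi P\ra=\la\widehat\beta P\ra_{Z^T_\Delta}+\int GP(\Omega)$.\\
{\bf c)} In a family with parameter $a$ in which $dv=\alpha+\bar\alpha+\dot v\,da$ and the reference bundle is fixed, $\p_a\la P\ra=\int\dot vP'(\Omega)$. Moreover,
$$
\frac\p{\p x_e}\la P\ra_{\Gamma,x}=\la\widehat\psi_eP'\ra_{\Gamma,x}+\int\gamma_eP'(\Omega).
$$
Both derivatives are understood in the integrated sense.
\end{lemma}

\paragraph{Proof.} The first formula is the definition. On the cycle we have $\Omega=\omega_0+d\alpha/2\pi i=\omega_0-d\bar\alpha/2\pi i$. For a form $\eta$ of type $(j,j)$,
$$
d\bigl((v\,d^c\eta-v^c\eta)Q\bigr)=\bigl(v\,dd^c\eta-(\Omega-\omega_0)\eta\bigr)Q+\frac{\alpha\,\p\eta-\bar\alpha\,\bar\p\eta}{2\pi i}\,Q .
$$
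In top degree the last term vanishes by Lemma~\ref{Lem:type}. Apply Stokes' formula to the part of the cycle where all lengths are at least $\varepsilon$, and let $\varepsilon\to0$. For smooth $\eta$ the boundary terms tend to zero, which proves~(a).

For $\eta=G$, on the face $\ell_\delta=\varepsilon$ we have $\gamma_\delta=O(1/\varepsilon)$. Every coefficient of $d\tau_\delta$ there is $O(\varepsilon^2)$, except in $d^c\gamma_\delta=-d\tau_\delta+\cdots$. So the boundary term tends to the integral of $v\beta Q$ over $Z^T_\Delta$. The poles $1/\ell_{\delta'}$ of the other Green functions do no harm, since $d\tau_{\delta'}$ comes with a factor $O(\ell_{\delta'})$ in those terms. This proves~(b).

In a family, put $\epsilon=\dot v\,da$. Lemma~\ref{Lem:type} now gives $\alpha\,Q(\Omega-d\epsilon/4\pi i)=0$, and the conjugate equality. Adding them we get $(\alpha+\bar\alpha)Q=v^c\,d\epsilon\,\p_uQ$. Up to an exact form this equals $\epsilon\,(\Omega-\omega_0)\p_uQ$. Hence, up to an exact form,
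$$
d(vQ)=\epsilon\bigl(Q+(\Omega-\omega_0)\p_uQ\bigr)=\epsilon\,P'(\Omega).
$$
The primitive of this exact form contains $da$, so Stokes' formula gives the first claim of~(c). If the reference bundle varies too, with derivative $\widehat\psi_e$, there is an additional term $v\,dx_e\,\psi_e(\p_u+\p_{u_0})Q$. Together with the derivative of $\hdeg P$ it gives $\la\widehat\psi_eP'\ra$. \QED

The last computation and~(a) also show that the brackets do not depend on the reference metric.

\subsection{Removing the saturated cells}

For any function $f$ of $\Gamma$ and $x$, write
$$
\sum\nolimits^*f=\sum_\Gamma\frac{(-1)^r}{|\Aut\Gamma|}\int_{y_1,\dots,y_r<0}f\,dx,
\qquad\mbox{and put}\qquad
\sH_k^T(P)=\sum\nolimits^*\la P^{(E)}\ra_{\Gamma,x}.
$$
Let $F$ be a smooth form $\eta$, or $v$, or $G$. Its {\em model} $F_\Gamma$ on $Z^T_{\Gamma,x}$ is, respectively,
$$
\eta,\qquad v-\sum_{e\in\Gamma}x_e\gamma_e,\qquad G_\Gamma+\sum_{e\in\Gamma}\gamma_e\beta_e .
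$$
Let $Z^\infty$ be formed by the cells without saturated cuts, with $s_j\in[0,\infty)$. Put $I_k(F,P)=\int_{Z^\infty}FP(\Omega)$.

\begin{lemma}\label{Lem:limit}
{\bf a)} The integral of $|FP(\Omega)|$ over each cell of $Z^\infty$ is bounded by a polynomial in $|k|+|b|$.\\
{\bf b)} As $T\to\infty$, the quantity $\sum^*\int F_\Gamma P^{(E)}(\Omega)$ tends to $I_k(F,P)$. It stays bounded for bounded $k$ and $b$.\\
{\bf c)} Exclude the closed surface of genus~$2$. The mean of $I_k(F,P)$ over the leaks is zero if $u^{g+1}$ divides $P$. It is zero for all $P$ if one of the surfaces is disconnected.
\end{lemma}

\paragraph{Proof.} {\bf a)} Expand the integrand in the coordinates $\ell,\tau,s$, using~\eqref{Omega} and Lemma~\ref{Lem:est}(a). The derivatives of $\log|q_e|$ are at most $R^C(1+\mu_e)^2$ and are absorbed by $A_e$. Each $d\tau_e$ comes with a factor at most $R^C\ell_e$. Each $ds_j$ comes from a smooth form, so it has a factor at most $R^Ce^{-s_j/CR}$. By Lemma~\ref{Lem:est}(b), the mean of $|v|+\gamma$ is at most $R^C(1+\sum s_j)\sum1/\ell_e$. Hence the integral is at most $R^C$.

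{\bf b)} Consider a cell of $Z^T_{\Gamma,x}$, with $x$ varying. For the edges of its saturated cuts, $|q_e|$ and its derivatives are exponentially small in $T$. So we may set these $q_e$ equal to zero in the smooth parts of the integrand. By~\eqref{v}, this replaces $F_\Gamma$ by its model on the smaller stratum. The forms $d\tau_e$ of these edges now occur only in $\Omega$. By~\eqref{Omega}, integrating over one of them differentiates $P$ once and leaves $dx_e$.

We obtain exactly the integral over the cell in which the saturated cuts are pinched. There is one change of sign for each such cut, since the top of the half-strip is traversed backwards. Thus the two options, saturated and pinched, cancel for every cut, and only $Z^\infty$ remains.

{\bf c)} By~(a) we may integrate in any order. Group the cells according to their chain of active cuts, and fix the partial sums of the leaks at these cuts. The integrand depends neither on the remaining leaks nor on the idle cuts. Summing over the idle cuts and averaging produces the product of the numbers $A$ of the levels between the active cuts. By Theorem~\ref{Thm:Id}, it vanishes unless every level has Euler characteristic $-1$.

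For a disconnected surface, this would prescribe the sum of the leaks in each component, which is impossible for generic $k$. For a connected one, we have $m-1$ linear equations $y_j=0$ on the lengths. For generic $k$ they leave at most $N-(m-1)=g$ independent lengths. So $\Omega^{g+1}=0$ by~\eqref{Omega}. \QED

Define $\sS_k$ as we defined $\sS$, with the following changes. The sum is over all level graphs $C$ with one cut, with weights $1/|\Aut C|$. The factor $w_C$ is replaced by the delta function $\delta(y_1)$. The function $\sH_C$ is replaced by the function $\sH_k$, defined next, of the pair $(X_-,X_+)$.

\begin{proposition}\label{Prop:k}
The limit $\sH_k=\lim_{T\to\infty}\sH_k^T$ exists and has polynomial growth in $k$ and $b$. It satisfies
\begin{align}
\sH_k(\sa(\eta)P)&=I_k(\eta,P),\label{K1}\\
\sH_k((u-\hL_0)P)&=I_k(v,P)-\sS_k(x_eP),\label{K2}\\
\sH_k(\widehat\xi P)&=I_k(G,P)+\sH_{k,\Delta}(\widehat\beta P)+\sS_k(\widehat\beta_eP),\label{K3}\\
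\sH_k(u^{N+1})&=(N+1)!\,\sum\nolimits^*h_\Gamma.\label{K4}
\end{align}
Here $\sH_{k,\Delta}$ refers to the surface with the curve of $\Delta$ replaced by two cusps.
\end{proposition}

\paragraph{Proof.} By Lemma~\ref{Lem:Stokes}(a,c), on the stratum $\Gamma$ we have
$$
\la((u-\hL_0)P)^{(E)}\ra=\int\Bigl(v-\sum x_e\gamma_e\Bigr)P^{(E)}(\Omega)+\sum_e\frac\p{\p x_e}\bigl(x_e\la P^{(E-1)}\ra\bigr).
$$
Apply $\sum^*$. The first term tends to $I_k(v,P)$. The second is a divergence, and gives integrals over the facets $y_j=0$. Collect the facets on which a given cut $C$ has zero defect. The other cuts form arbitrary chains in $X_-$ and $X_+$. On the facet their defects are the defects computed in $X_-$ and $X_+$. So the sum is $-\sS_k(x_eP)$, formed with $\sH_k^T$ in place of $\sH_k$.

If $P$ does not involve $u$, then $\sH^T_k(P)$ is bounded and independent of $T$. By induction on the dimension and on the degree in $u$, the relation just obtained and Lemma~\ref{Lem:limit} give bounded convergence, polynomial growth, and~\eqref{K2}. Equation~\eqref{K1} follows from Lemmas~\ref{Lem:Stokes}(a) and~\ref{Lem:limit}(b).

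Similarly, Lemma~\ref{Lem:Stokes}(b,c) gives
$$
\la\widehat\xi P^{(E)}\ra=\int\Bigl(G_\Gamma+\sum\gamma_e\beta_e\Bigr)P^{(E)}(\Omega)+\la\widehat\beta P^{(E)}\ra_{\rm tr}-\sum_e\frac\p{\p x_e}\la\widehat\beta_eP^{(E-1)}\ra,
$$
where the middle term is the sum over the transversal branches. After applying $\sum^*$, the first term gives $I_k(G,P)$ and the facets $y_j=0$ give $\sS_k(\widehat\beta_eP)$. The facets $x_e=0$ give the terms of $\sH_{k,\Delta}$ in which the two new cusps are on different levels. The middle term gives those in which they are on the same level. This proves~\eqref{K3}.

Finally, take $P=u^{N+1}$ and vary $T$. Then $\dot v$ is the sum of the defects of the saturated and pinched cuts. In Lemma~\ref{Lem:Stokes}(c) it is integrated against the top power of $\Omega$. This power vanishes on the cells with an active cut, and does not depend on $T$ on the other cells. Thus $\sH_k^T(u^{N+1})$ is an affine function of $T$. It has a limit, so it is constant. Its value at $T=0$ is given by~\eqref{K4}. \QED

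\subsection{Proof of the recursion}\label{Ssec:Proof}

Let $\sH$ be the mean of $\sH_k$ over the leaks. If one of the surfaces is disconnected, then $\sH=0$. Indeed, for $P$ not involving $u$ this is Lemma~\ref{Lem:empty}. The general case follows by induction from~\eqref{K2} and Lemma~\ref{Lem:limit}(c), since a nonempty cut of a disconnected surface has a disconnected side. Therefore only graphs with two vertices contribute to the mean of $\sS_k$. For the same reason $\sH_\Delta=0$ if $\Delta$ is not a loop.

Now let $u^{g+1}$ divide $P$. By~\eqref{K1} and Lemma~\ref{Lem:limit}(c), we have $\sH(\sa(\eta)P)=0$. For closed $\eta$ this number is given by the formula for $\sV(\eta P)$. So the tautological class whose degree defines $\sV(P)$ is zero in cohomology. In particular $\sV(P)=0$.

The stack $\ocM_{g,n}$ is smooth and proper over $\Z$, so this class is numerically trivial on every closed fiber. Hence $\sH(u^jY)=0$ for $j>g$ and every cycle $Y$ contained in a closed fiber. Two smooth arithmetic lifts of a Chow class differ by such cycles and by some $\sa(\eta)$, see~\cite[Section~3.3]{GS}. Thus $\sH$ is well defined on $u^{g+1}\cT[u]$.

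It remains to check the Leibniz rule. For a pair of surfaces the cycles are products, and $v=v_-+v_+$. Multiply first $v_-$ and then $v_+$, together with their forms $\alpha$, by a parameter running from 0 to~1. Lemma~\ref{Lem:Stokes}(c) then expresses the bracket of the product as the bracket of one factor times the ordinary degree on the other, plus the symmetric term. This justifies the use of $h_\Gamma$ in~\eqref{K4}. As the two groups of leaks are independent, it also gives~\eqref{Leib}.

Now average~\eqref{K4}, \eqref{K2} and~\eqref{K3}. The terms $I_k$ disappear, and we obtain~\eqref{R1}, \eqref{R2} and~\eqref{R3}. The integrals converge because $W_\Gamma$ and $w_C$ decay exponentially, while the other factors grow polynomially. Theorem~\ref{Thm:Rec} is proved. \QED

\section{Solving the recursion}\label{Sec:End}

\subsection{Boundary expressions from double ramification cycles}

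Denote by $\cT_\p\subset\cT$ the ideal generated by the classes $i_*\beta$.

\begin{lemma}\label{Lem:DR}
If $(g,n)\ne(0,3),(1,1),(2,0)$, then every class of degree $N-g$ in $\cT$ lies in $\cT_\p$.
\end{lemma}

\paragraph{Proof.} Put $\Lambda_a=\kappa_1-\sum a_i^2\psi_i$, where the $a_i$ are integers with sum $m$. Pixton's formula for the twisted double ramification cycle~\cite[Section~1]{JPPZ} has the form $e^{-\Lambda_a/2}(1+B)$, where $B$ is a linear combination of classes $i_*\beta$. Its components of degree greater than $g$ vanish in the Chow ring~\cite{CJ}. The coefficient of each decorated graph in $B$ is a polynomial in the sums of the $a_i$ over the vertices; this result of Pixton is proved in~\cite[Section~4]{Sp}. So $\Lambda_a^{g+1}$ is a combination of classes $\Lambda_a^j\,i_*\beta$.

Suppose now that $\sum a_i=m+2d$ with $d\ge0$. Add $d$ points of weight $-1$ and take this relation on $\ocM_{g,n+d}$. Multiply it by the $\psi$-class of the last point, forget this point, and repeat $d$ times. After multiplication by the last $\psi$-class, the classes $\Lambda_a$ and $\psi_e$ coincide with their pull-backs, and the graphs that become unstable contribute zero. Each push-forward therefore only produces the factor $2g_v-2+n_v$ of the vertex carrying the point.

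Divide the result by $m(m+1)\cdots(m+d-1)$. We obtain a relation of the same form on $\ocM_{g,n}$. Its coefficients are the means of Pixton's polynomials over the P\'olya urn distribution of $d$ points among the vertices. The moments of this distribution are polynomials in $d$. So the relation is polynomial in $a$. For $n\ge1$ it holds on a Zariski dense set, hence for all $a$. The classes $\Lambda_a^{g+1}$ span all polynomials of degree $g+1$ in $\kappa_1$ and the $\psi_i$. For $n=0$, take the relation with $n=1$ and $a_1=1$, and push it forward once more in the same way. This proves the lemma when $N-g\ge g+1$, that is, when $g+n\ge4$.

There remain $(1,2)$, $(2,1)$ and $(3,0)$, for which $N-g=g$. Every monomial of degree at least $\max(g,1)$ in the $\kappa$- and $\psi$-classes is a push-forward of tautological classes from the boundary; this is Ionel's vanishing theorem in the form proved in~\cite{FP}. Applying it repeatedly leaves strata without decorations, with one exception in $\ocM_3$. The exception is a genus~2 curve attached to a nodal rational tail and decorated by $\psi$ or $\kappa_1$. There $\psi=\psi_e$, and $\kappa_1-\psi$ is a boundary class on $\ocM_{2,1}$. \QED

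\paragraph{Proof of Theorem~\ref{Thm:Det}.} We compute $h$ and $\sH$ by induction on $N$. For $(0,3)$ and $(1,1)$, the only value of $\sH$ is $\sH(u^{N+1})=(N+1)!\,h$, which is given by Proposition~\ref{Prop:Init}. The type $(2,0)$ is also covered there, and it never occurs as a vertex of a graph with edges.

In the other cases, \eqref{R2} reduces any value of $\sH$ to values $\sH(u^{g+1}\xi)$ with $\deg\xi=N-g$. By Lemma~\ref{Lem:DR} and~\eqref{R3}, these are expressed through moduli spaces of smaller dimension. Then~\eqref{R1} gives $h_{g,n}$. All the steps are linear in $\theta$. \QED

\subsection{The initial conditions}

It remains to prove the second formula of Proposition~\ref{Prop:Init}. For $(1,1)$ and $(2,0)$, Mumford's relations give a section $s$ of $\Lambda$ over $\Z$, in the sense of real divisors, whose divisor is the boundary with the multiplicities $\nu$. By Lemma~\ref{Lem:Stokes}(a,b) with $T=0$,
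$$
(N+1)h_{g,n}=\sum_\Delta\frac{\nu_\Delta h_\Delta}{|\Aut\Delta|}-\int\log\|s\|^2\,\frac{\Omega^N}{N!}.
$$
The sum of $\chi$ over the pants decompositions of type $\Pi$ equals~1. For the torus this is Mirzakhani's identity. In genus~2 it follows from the torus case and the identity $\sum\arctan e^{-\ell_0/4-\ell_1/2}=3\pi/2$ of~\cite{MS,TWZ}. The latter sum is over pairs of disjoint simple geodesics, the first separating and the second not.

So we can unfold the integral, and it remains to average $\log\|s\|^2$ over the twists. On the polydisk, $s/\sigma$ is $\prod q_e^{\nu_e}$ times a holomorphic unit. This unit has absolute value~1 at the origin, since the leading term of $s$ and the frame $\sigma$ are both integral generators there. By the mean value property, the mean of $-\log\|s\|^2$ equals $\theta_\Pi+\sum(\nu_e-x_e)\p\theta_\Pi/\p x_e$. \QED

\end{document}
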